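\documentclass[11pt]{amsart}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\QF}{QF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fq}{{\mathfrak q}}
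\newcommand{\fQ}{{\mathfrak Q}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\rhat}{\widehat{\rho}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Effective bounds for asymptotic resurgence on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal affine variety of dimension $d$ and degree $e$ in characteristic zero, whose points have multiplicity at most $\mu$. We prove that every ideal of big height $h$ on $X$ has asymptotic resurgence at most $h\,e^{6d+4\mu}$. Thus the Ein--Lazarsfeld--Smith containment holds on all normal varieties, up to integral closure, with an explicit slope that depends only on the dimension and the degree. The same constant gives a local-to-global inequality for the resurgence of any graded family with respect to the powers of an ideal. The bound has the right shape: for fixed $\mu$ we construct normal surfaces carrying prime ideals whose asymptotic resurgence is at least a constant times $e^{\mu-1}$. In particular, no bound polynomial in the degree exists. The main tool is a Harnack-type inequality that compares a function with its norms under linear projections.
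\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec.intro}

Ein, Lazarsfeld and Smith \cite{ELS} and Hochster and Huneke \cite{HH} proved that $I^{(hr)}\subseteq I^r$ for an ideal $I$ of big height $h$ in a regular ring containing a field. The resurgence $\rho(I)$ of Bocci and Harbourne \cite{BH} and the asymptotic resurgence $\rhat(I)$ of Guardo, Harbourne and Van Tuyl \cite{GHV} record the best slopes in such containments. So in the regular case $\rhat(I)\le\rho(I)\le h$. Bisui, H\`a and Mahato \cite{BHM} recently showed that the last inequality is strict for radical ideals with $h\ge2$.

H\`a, Kumar, H.\,D.~Nguyen and T.\,T.~Nguyen \cite{HKNN} extended both invariants to a pair of graded families in any Noetherian ring, by setting
\begin{align*}
\rho(\fa_\bullet,\mathfrak b_\bullet)&=\sup\{s/r \mid \fa_s\not\subseteq\mathfrak b_r\},\\
\rhat(\fa_\bullet,\mathfrak b_\bullet)&=\sup\{s/r \mid \fa_{sl}\not\subseteq\mathfrak b_{rl}\text{ for } l\gg1\}.
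\end{align*}
For filtrations, they characterized the finiteness of $\rho$ topologically. Generalizing \cite{DFMS}, they also showed that $\rhat(I)=\rho(I^{(\bullet)},\overline{I^\bullet})$ on every affine variety, and that this number is computed by Rees valuations. These results do not say how large the number can be when the variety is singular. That is the question we study.

Swanson \cite{Sw} proved that $\rho(I)$ is finite whenever the symbolic and adic topologies of $I$ agree. The existence of a bound valid for all primes of a given ring is known as the uniform symbolic topology property. It has been studied for isolated singularities \cite{HKV09}, finite extensions \cite{HKV15}, hypersurfaces \cite{HK}, toric rings \cite{Wa}, and diagonally or strongly $F$-regular rings \cite{CS,Po}. Explicit constants are known under such structural hypotheses; for instance, Luo and Polstra \cite{LP} obtain effective containments from the $F$-signature. Our aim is a bound that assumes nothing about the singularities beyond normality and that is \emph{uniform in the variety as well as in the ideal}.

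Throughout, $\kk$ is an algebraically closed field of characteristic zero, and $X\subseteq\Aff^n$ is an irreducible normal closed subvariety with coordinate ring $S$. We write $d\ge1$ for its dimension, $e$ for the degree of its projective closure, and $\mu\le e$ for the largest multiplicity of a point of $X$. Put
$$C=e^{6d+4\mu}.$$
For a nonzero proper ideal $I\subseteq S$, the big height is the largest height of an associated prime of $S/I$, and $I^{(m)}=\bigcap_{Q\in\Ass(S/I)}(I^mS_Q\cap S)$.

\medskip

\noindent\textbf{Theorem \ref{thm.main}.} Let $I\subseteq S$ be a nonzero proper ideal of big height $h$. Then
$$I^{(hCr)}\subseteq\overline{I^r}\quad\text{for all }r\ge1,\qquad\text{and}\qquad \rhat(I)\le hC.$$
More generally, every graded family $\fa_\bullet$ of nonzero ideals satisfies
$$\rhat(\fa_\bullet,\overline{I^\bullet})\le hC\max_{Q\in\Ass(S/I)}\rhat(\fa_\bullet S_Q,\overline{I^\bullet}S_Q).$$

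\medskip

In particular, the single number $d\,e^{6d+4e}$ bounds the asymptotic resurgence of all ideals on all normal varieties of dimension $d$ and degree $e$. Huneke's uniform Brian\c con--Skoda theorem then gives $I^{(hC(r+c))}\subseteq I^r$, where only the intercept $c$ depends on $X$ (Corollary \ref{cor.ordinary}).

The constant $C$ is large, but the multiplicity does belong in the exponent.

\medskip

\noindent\textbf{Theorem \ref{thm.lower}.} For all $\mu\ge2$ and $b\ge1$ there is a normal affine surface of degree at most $2b\mu^3$, whose points have multiplicity at most $\mu$, carrying a prime ideal $Q$ with $\rhat(Q)>b^{\mu-1}$.

\medskip

Hence, in fixed dimension $d\ge 2$ and for $e$ large compared with $\mu$, the worst asymptotic resurgence is $e^{\Theta(\mu)}$.

Theorem \ref{thm.main} follows from a statement about a single function. Let $\cN(f)\subseteq S$ be the ideal generated by the norms of $f$ under the finite linear projections $X\to\Aff^d$ of degree $e$.

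\medskip

\noindent\textbf{Theorem \ref{thm.norm}.} For every $f\in S$ we have $f^{C}\in\overline{\cN(f)}$.

\medskip

The norm of $f$ at a point $y$ is the product of the values of $f$ at the points $y'$ in the fiber through $y$. We must show that $f(y')$ cannot be much smaller than $f(y)$ on a logarithmic scale. If it were, the characteristic polynomial of $f$ would have a large gap in its Newton polygon. We show that such a gap disconnects $X$ over a ball and separates $y$ from $y'$. On the other hand, nearby points of $X$ are always connected inside a ball of controlled size.

Several ingredients come from earlier work. Passing to a regular subring is a familiar step in this subject (see \cite{HKV15,HK}), and the argument we run there is that of \cite{ELS}. The ideal $\cN(f)$ is a relative of the ideal of Chow equations used by Koll\'ar \cite{Ko}. Lemma \ref{lem.connect} follows the cutting procedure behind effective \L ojasiewicz inequalities (cf.\ \cite{JKS,Ko}). Proposition \ref{prop.harnack} is a form of Izumi's inequality \cite{Iz} that is uniform over all centers and radii. Viewing Izumi's inequality as an estimate on a space of valuations goes back to \cite{BFJ}. We do not treat positive characteristic, and for general $X$ we do not bound the intercept $c$.

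Section \ref{sec.norms} shows that norms of elements of symbolic powers lie in ordinary powers. Section \ref{sec.balls} contains the two results on connected components. They are combined in Section \ref{sec.bound} to prove the upper bounds. Section \ref{sec.lower} constructs the examples. We use \cite{SH} for integral closure and \cite{La} for multiplier ideals.

\section{Symbolic powers and norms}\label{sec.norms}

In this section we reduce the containment problem on $X$ to a comparison between a function and its norms. We first collect the facts about projections that will be used.

\begin{definition}
Let $Z\subseteq\Aff^M$ be an irreducible variety of dimension $l$ and degree $D$. A linear map $\pi:\Aff^M\to\Aff^l$ is \emph{admissible} for $Z$ if its projectivized kernel, viewed at infinity, misses the projective closure of $Z$.
\end{definition}

Admissible maps form a dense open set. Such a map makes $\kk[Z]$ a finite extension of degree $D$ of $A=\kk[x_1,\dots,x_l]$. For $f\in\kk[Z]$ let
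$$\chi_f(T)=T^D-c_1T^{D-1}+\dots+(-1)^Dc_D$$
be the characteristic polynomial of $f$ over the quotient field $\QF(A)$, and put $N_\pi f=c_D$. We have the following standard properties.
\begin{enumerate}
\item[(N1)] The $c_i$ lie in $A$, and $N_\pi f\in f\,\kk[Z]$. If $f$ is a linear form, then $\deg c_i\le i$.
\item[(N2)] Let $K\supseteq\kk$ be algebraically closed and $a\in K^l$. The roots of the specialization of $\chi_f$ at $a$ are the values of $f$ at the points of $Z(K)$ over $a$.
\end{enumerate}
The degree bound in (N1) holds because the homogeneous coordinate ring of the closure of $Z$ is finite over $\kk[x_0,\dots,x_l]$. Property (N2) holds because $\chi_f$ is a power of the minimal polynomial of $f$ and $Z\to\Spec A[f]$ is surjective.

For $f\in S$ we set $\cN(f)=(N_\pi f\mid \pi\text{ admissible for }X)\subseteq S$.

\begin{proposition}\label{prop.normcont}
Let $I\subseteq S$ be a nonzero proper ideal of big height $h$. Suppose that $f\in S$ lies in $\overline{I^m}S_Q$ for every $Q\in\Ass(S/I)$. Then $(N_\pi f)^h\in I^m$ for every admissible $\pi$.
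\end{proposition}

\begin{proof}
We may assume $f\ne0$. Put $F=N_\pi f\in A$, and let $\cJ=\cJ(F^{h/m})\subseteq A$ be the multiplier ideal. Let $\fQ$ be a component of an irredundant primary decomposition of $I$, with radical $Q$. The ideal $\fa=\fQ\cap A$ is primary to $\fq=Q\cap A$, which has height at most $h$.

We claim that $F\in\overline{\fa^m}A_\fq$. It suffices to show that $u(F)\ge m\,u(\fa)$ for each discrete valuation $u$ of $\QF(A)$ centered on $\fq$. Extend $u$ to a Galois closure of $\QF(S)$. Composing with the $e$ embeddings of $\QF(S)$ gives valuations $w_1,\dots,w_e$ such that $u(N_\pi g)=\sum_iw_i(g)$ for $g\in S$.

Each $w_i$ is centered on a prime of $S$ over $\fq$. If this prime is $Q$, then $w_i(f)\ge m\,w_i(I)\ge m\,w_i(\fQ)$. Otherwise it does not contain $Q$, so $w_i(\fQ)=0$ and again $w_i(f)\ge m\,w_i(\fQ)$. A general $\kk$-linear combination $g$ of generators of $\fQ$ has $w_i(g)=w_i(\fQ)$ for all $i$, and $N_\pi g\in\fa$ by (N1). Therefore
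$$u(F)\ge m\sum_iw_i(\fQ)=m\,u(N_\pi g)\ge m\,u(\fa),$$
as claimed.

The ideal $\fa A_\fq$ has a reduction with at most $h$ generators. By the claim and Skoda's theorem \cite[\S9.6]{La}, $\cJ A_\fq\subseteq\cJ(\fa^h)A_\fq\subseteq\fa A_\fq$. Since $\fa$ is primary, $\cJ\subseteq\fa\subseteq\fQ$. This holds for every $\fQ$, so $\cJ\subseteq I$. Subadditivity \cite[Theorem 9.5.20]{La} now gives $F^h\in\cJ(F^h)\subseteq\cJ^m\subseteq I^m$.
\end{proof}

\section{Connected components over small balls}\label{sec.balls}

This section proves two statements that pull in opposite directions. Lemma \ref{lem.connect} connects nearby points of $X$. Proposition \ref{prop.gap} disconnects $X$ when a function has very different sizes on different sheets.

Let $\kk'\supseteq\kk$ be an algebraically closed field, and let $K$ be the completion of an algebraic closure of $\kk'((t))$. Its valuation $v$ is normalized by $v(t)=1$. Its valuation ring is denoted $K^\circ$, and its residue field is $\kk'$. We fix compatible powers $t^s\in K$ for $s\in\QQ$. The valuation of a vector is the least valuation of its entries.

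For $a\in(K^\circ)^l$ and $s>0$, the \emph{Gauss valuation} with center $a$ and depth $s$ is
$$\gamma_{a,s}\Big(\sum_\alpha g_\alpha(x-a)^\alpha\Big)=\min_\alpha\{v(g_\alpha)+s|\alpha|\}.$$
If $g$ is a nonzero polynomial over $\kk$, then all $g_\alpha$ lie in $K^\circ$, and those of top degree lie in $\kk$. Hence
\begin{equation}\label{eq.degree}
0\le\gamma_{a,s}(g)\le s\deg g\qquad\text{for }0\ne g\in\kk[x].
\end{equation}
This bound does not depend on $a$, and it is the source of all uniformity below.

We regard points of Berkovich spaces as additive semivaluations, and we use three facts.
\begin{enumerate}
\item[(B1)] Let $W$ be a closed analytic subspace of pure dimension $l$ of the closed unit polydisc over $K$. For each analytic function $g$ on $W$, the minimum of $w(g)$ over $w\in W$ is attained on the Shilov boundary. At a Shilov point, the residues of the coordinates generate a field of transcendence degree $l$ over $\kk'$. See \cite[Proposition 2.4.4]{Be90} and \cite[\S6.3]{BGR}.
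\item[(B2)] The connected components of an affinoid space are arcwise connected and are cut out by idempotents \cite[Theorem 3.2.1 and Corollary 7.4.2]{Be90}.
\item[(B3)] Over a complete algebraically closed field of residue characteristic zero, a connected finite \'etale cover of a closed annulus is obtained by extracting a root of the coordinate \cite[Theorem 6.3.5]{Be93}. In particular, it stays connected over every concentric subannulus.
\end{enumerate}

For a variety $Z\subseteq\Aff^M$ over $\kk$, a point $p\in Z(K^\circ)$ and a positive rational number $s$, let $Z(p,s)$ be the affinoid domain of $Z_K^{\rm an}$ on which every coordinate differs from that of $p$ by a function of valuation at least $s$.

\begin{lemma}\label{lem.connect}
Assume $e\ge2$. Let $y,y'\in X(K^\circ)$ satisfy $v(y-y')\ge s$ for a positive rational number $s$. Then $y$ and $y'$ lie in the same connected component of $X(y,s/e^{6d})$.
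\end{lemma}

\begin{proof}
Let $H_1,\dots,H_n$ be the coordinate differences that define the diagonal of $\Aff^n\times\Aff^n$, and put $s_j=s/e^{3j}$. We construct irreducible $\kk$-varieties $Z_j\subseteq X\times X$ of dimension $2d-j$ and degree at most $e^2$, together with points $p_j\in Z_j(K^\circ)$ such that $v(H_i(p_j))\ge s_j$ for all $i$. Start with $Z_0=X\times X$ and $p_0=(y,y')$, and stop as soon as $Z_j$ lies in the diagonal.

Suppose that some $H=H_i$ is nonzero on $Z_j$. Then $l=\dim Z_j\ge1$, since otherwise $H(p_j)$ would be a nonzero constant of positive valuation. Let $W_j$ be the connected component of $Z_j(p_j,s_{j+1})$ containing $p_j$, and let $w$ be one of its Shilov points. By (B1), for a general $\kk$-linear map $\lambda:\Aff^{2n}\to\Aff^l$ the components of $t^{-s_{j+1}}(\lambda-\lambda(p_j))$ have algebraically independent residues at $w$. Thus $\lambda(w)$ is a Gauss valuation of depth $s_{j+1}$. We may also take $\lambda$ admissible for $Z_j$. Then (N1) and \eqref{eq.degree} give
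$$w(H)\le w(N_\lambda H)\le e^2s_{j+1}<s_j\le v(H(p_j)).$$
If $H$ were a unit on $W_j$, this would contradict (B1) for $1/H$. So $H$ has a zero $p_{j+1}\in W_j(K)$.

Let $Z_{j+1}$ be an irreducible component of $Z_j\cap\{H=0\}$ through $p_{j+1}$. It is defined over $\kk$ and has degree at most $e^2$. Since $v(p_{j+1}-p_j)\ge s_{j+1}$, we have $v(H_i(p_{j+1}))\ge s_{j+1}$ for all $i$.

The process stops after at most $2d$ steps. The sets $W_j$ form a connected chain from $(y,y')$ to a point $(y'',y'')$ of the diagonal. Its two projections are connected subsets of $X(y,s_{2d})$ joining $y$ and $y'$ to $y''$.
\end{proof}

For the second result, assume again that $e\ge2$. Fix an admissible $\pi$ for $X$, with corresponding subring $A=\kk[x_1,\dots,x_d]\subseteq S$. Fix also a point $a\in\kk[[t]]^d$ and a positive rational number $\sigma$. Choose $M$ such that $t^\sigma$ lies in $F=\kk((t^{1/M}))$. Put
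$$z_i=(x_i-a_i)/t^\sigma,\qquad \cT=F\langle z_1,\dots,z_d\rangle,\qquad\gamma=\gamma_{a,\sigma},$$
where $\cT$ is the Tate algebra. Let $\cH$ be the completion of $\QF(\cT)$ with respect to $\gamma$. It is discretely valued, with uniformizer $t^{1/M}$ and residue field $\kk(z)$.

The ring $S_\cT=S\otimes_A\cT$ is the algebra of an affinoid domain in $X_F^{\rm an}$, so it is normal. Since $\cT$ is flat over $A$, it embeds in $S_\cH=S\otimes_A\cH$, which is a product of finite extensions of $\cH$.

Let $0\ne f\in S$. Order the roots $f_1,\dots,f_e$ of $\chi_f$ in an algebraic closure of $\cH$ so that their valuations satisfy
$$0\le u_1\le\dots\le u_e<u_{e+1}:=\infty,\qquad\text{and put}\qquad\phi_j=u_1+\dots+u_j .$$
The function $j\mapsto\phi_j$ is the Newton polygon, that is, the lower convex hull of the points $(j,\gamma(c_j))$, with $c_0=1$. If $u_j<u_{j+1}$, then
\begin{equation}\label{eq.vertex}
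\gamma(c_j)=\phi_j<\gamma(c_j-f_1\cdots f_j).
\end{equation}
In that case let $\eps_j\in S_\cH$ be the idempotent that equals $1$ exactly on the factors where $f$ has valuation at most $u_j$. We also put $\phi_0=0$ and $\eps_0=0$.

\begin{proposition}\label{prop.gap}
If $0\le j\le e$ and $u_{j+1}>(e^4-1)\phi_j$, then $\eps_j\in S_\cT$.
\end{proposition}

\begin{proof}
We may assume $0<j<e$. The hypothesis implies $u_j<u_{j+1}$. Put $b=e^4/2$.

By (N1), the discriminant of the characteristic polynomial of a general linear form is a nonzero element of $A$ of degree at most $e(e-1)$. Let $\Delta$ be its squarefree part, so that $\pi|_X$ is \'etale where $\Delta\neq0$. After a linear change of coordinates over $\kk$, we may assume that $\Delta$ contains the monomial $x_i^{\deg\Delta}$ for every $i$.

\smallskip
\emph{Step 1: restriction to a disc.} Fix $i$. Let $F_i$ be the closure of $F(z_l\mid l\ne i)$ in $\cH$, and put $\cT_i=F_i\langle z_i\rangle\subseteq\cH$. Let $\Gamma$ be the affinoid curve with algebra $S\otimes_A\cT_i$. Extending scalars to the completed algebraic closure $L$ of $F_i$, we obtain a finite map
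$$\Gamma_L\longrightarrow\DD=\{v(x_i-a_i)\ge\sigma\}$$
onto a closed disc. The curve $\Gamma_L$ is normal, because in characteristic zero the generic fiber of $X\to\Aff^{d-1}$ is geometrically normal.

The branch points are roots of $\Delta$, viewed as a polynomial in $x_i$. These roots have nonnegative valuation. Up to a constant, the product of their squared differences is a nonzero polynomial over $\kk$, of degree at most $e^4$, in the other variables. By \eqref{eq.degree}, distinct roots $\alpha,\alpha'$ satisfy $v(\alpha-\alpha')\le b\sigma$. So each open disc
$$D_\alpha=\{v(x_i-\alpha)>b\sigma\},\qquad\alpha\in\DD(L),$$
contains at most one branch point. Let $\Sigma\subseteq\DD$ be the complement of the union of these discs. It contains the Gauss point of $\DD$.

\smallskip
\emph{Step 2: the gap persists over $\Sigma$.} We claim that
\begin{equation}\label{eq.compare}
\gamma(g)\le\zeta(g)\le b\,\gamma(g)\qquad\text{for }\zeta\in\Sigma\text{ and }0\ne g\in A.
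\end{equation}
By Gauss's lemma, $g$ is a product of polynomials in $x_i$ of degree at most one with coefficients in $L^\circ$. A factor with no zero in $\DD$ has constant nonnegative valuation on $\DD$. The remaining factors can be taken to be $x_i-\alpha$ with $\alpha\in\DD(L)$. Such a factor has valuation $\sigma$ at the Gauss point and valuation in $[\sigma,b\sigma]$ at $\zeta$. This proves \eqref{eq.compare}.

Let $u'_1\le\dots\le u'_e$ be the valuations of the roots of $\chi_f$ at $\zeta$, with partial sums $\phi'_l$. By \eqref{eq.vertex} and \eqref{eq.compare}, we have $\phi'_j\le\zeta(c_j)\le b\phi_j$ and $\phi'_{j+1}\ge\phi_{j+1}$. Hence
$$u'_j\le b\phi_j<u_{j+1}-(b-1)\phi_j\le u'_{j+1},$$
where the middle inequality is the hypothesis. So on the preimage of $\Sigma$, the continuous function $w\mapsto w(f)$ omits a fixed nonempty open interval, which lies between $u_j$ and $u_{j+1}$.

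\smallskip
\emph{Step 3: arcs avoid the small discs.} Let $\Omega$ be a connected component of the preimage of $D_\alpha$, where we take $\alpha$ to be the branch point if there is one. By normality, $\Omega$ stays connected after the fiber over $\alpha$ is removed. Exhaust the punctured disc by closed annuli and apply (B3). We see that the part $\Omega_s$ of $\Omega$ over $\{b\sigma<v(x_i-\alpha)<s\}$ is connected for each $s>b\sigma$.

The boundary of $\Omega$ is the intersection of the nested compact connected sets $\overline{\Omega_s}$, so it is connected. It lies in the finite fiber over the boundary point of $D_\alpha$. Hence it is a single point. Consequently, an injective path whose endpoints are outside $\Omega$ cannot enter $\Omega$.

Now take two points over the Gauss point that lie in the same connected component of $\Gamma_L$. By (B2) they are joined by an injective path, and this path lies over $\Sigma$. By Step 2, the valuations of $f$ at the two points are both at most $u_j$ or both at least $u_{j+1}$.

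The same holds on $\Gamma$, because $\Gamma$ is the quotient of $\Gamma_L$ by the Galois group, so that each of its components is the image of a component of $\Gamma_L$. The points of $\Gamma$ over the Gauss point correspond to the factors of $S_\cH$. By (B2), $\eps_j$ therefore comes from an idempotent of $S\otimes_A\cT_i$. In particular,
$$\Tr(\eps_jg)\in\cT_i\qquad\text{for all }g\in S\text{ and all }i.$$

\smallskip
\emph{Step 4: extension to the polydisc.} We have $\bigcap_i\cT_i=\cT$. Indeed, an element of the intersection with nonnegative valuation has residue in $\bigcap_i\kk(z_l\mid l\ne i)[z_i]=\kk[z]$. Subtract this polynomial, divide by $t^{1/M}$, and repeat.

Let $g_1,\dots,g_e\in S$ be a basis of $\QF(S)$ over $\QF(A)$, with dual basis $g_1^*,\dots,g_e^*$ for the trace form. Then $\eps_j=\sum_l\Tr(\eps_jg_l)g_l^*$ lies in the total ring of fractions of $S_\cT$. It is idempotent and $S_\cT$ is normal, so $\eps_j\in S_\cT$.
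\end{proof}

\section{Upper bounds for resurgence numbers}\label{sec.bound}

We now play Lemma \ref{lem.connect} against Proposition \ref{prop.gap}. The result is Proposition \ref{prop.harnack}, which bounds the order of $f$ at a generic neighbor of an arc by its order along the arc itself. The upper bounds follow from it quickly.

\begin{proposition}\label{prop.harnack}
Assume $e\ge2$. Let $y\in X(\kk[[t]])$, and let $y'=y+t^s\omega\in X(K)$, where $s$ is a positive rational number and $\omega\in(K^\circ)^n$. Suppose that the residue $\xi\in\kk'^{\,n}$ of $\omega$ generates a field of transcendence degree at least $d$ over $\kk$. Then every $f\in S$ satisfies
$$v(f(y'))\le e^{6d+4\mu-4}\,v(f(y)).$$
\end{proposition}

\begin{proof}
We may assume that $u=v(f(y))$ is finite. Let $y_0\in X(\kk)$ be the center of the arc $y$. A general $\kk$-linear map $\pi:\Aff^n\to\Aff^d$ is admissible and has the following properties:
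\begin{enumerate}
\item[(i)] the entries of $\pi(\xi)$ are algebraically independent over $\kk$;
\item[(ii)] the components of $\pi-\pi(y_0)$ generate a reduction of the maximal ideal of $\mathcal O_{X,y_0}$;
\item[(iii)] $f$ does not vanish at any point other than $y_0$ in the fiber of $\pi|_X$ through $y_0$.
\end{enumerate}
For (iii), note that the projection of $\{f=0\}$ from $y_0$ has dimension at most $d-1$ in $\PP^{n-1}$. We use the notation preceding Proposition \ref{prop.gap}, with this $\pi$, with $a=\pi(y)$, and with $\sigma=s/e^{6d}$.

The residue of $\chi_f$ for $\gamma$ is its specialization at $\pi(y_0)$. By (iii), the multiplicity of $0$ as a root of this polynomial is at most the local degree of $\pi|_X$ at $y_0$. By (ii), that degree is the multiplicity of $X$ at $y_0$. Hence at most $\mu$ of the $u_i$ are positive.

Let $j\in\{0,\dots,e\}$ be the least index with
$$u_{j+1}>\max\{u,\ (e^4-1)\phi_j\}.$$
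For $i<j$ we have $\phi_{i+1}\le\max\{\phi_i+u,\ e^4\phi_i\}$. Since $\phi_i=0$ for $i\le e-\mu$, induction gives
\begin{equation}\label{eq.phi}
\phi_j\le e^{4(\mu-1)}u .
\end{equation}

By Proposition \ref{prop.gap}, $\eps=\eps_j$ lies in $S_\cT$. Put $\chi^-=\prod_{i\le j}(T-f_i)$ and $\chi^+=\prod_{i>j}(T-f_i)$. The power sums of their roots are traces of elements of $S_\cT$, so both polynomials have coefficients in $\cT$. Moreover,
$$\eps\,\chi^-(f)=0=(1-\eps)\,\chi^+(f)\quad\text{in }S_\cT .$$
Elements of $S_\cT$ define analytic functions on $X(y,\sigma)$, which contains $y$ and $y'$.

Suppose that $\eps(y)=0$. Then $f(y)$ is a root of the specialization of $\chi^+$ at $a$, whose $l$-th coefficient has valuation at least $lu_{j+1}$. This gives $u\ge u_{j+1}$, contrary to the choice of $j$. So $\eps(y)=1$, and Lemma \ref{lem.connect} yields $\eps(y')=1$.

Thus $f(y')$ is a root of the specialization of $\chi^-$ at $\pi(y')$. All roots of this polynomial lie in $K^\circ$, so
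$$v(f(y'))\le v\big(G(\pi(y'))\big),\qquad\text{where } G=f_1\cdots f_j=\sum_\beta G_\beta z^\beta\in\cT .$$

Since $c_j\in A$, the coefficient of $z^\beta$ in $c_j$ has valuation at least $\sigma|\beta|$. By \eqref{eq.vertex}, there is therefore an exponent $\alpha$ with $v(G_\alpha)=\phi_j$ and $\sigma|\alpha|\le\phi_j$. At $\pi(y')$ we have $z=t^{s-\sigma}\pi(\omega)$, so (i) gives
$$v\big(G(\pi(y'))\big)=\min_\beta\{v(G_\beta)+(s-\sigma)|\beta|\}\le\phi_j+(s-\sigma)\frac{\phi_j}{\sigma}=e^{6d}\phi_j .$$
Together with \eqref{eq.phi}, this proves the proposition.
\end{proof}

Recall that $f\in\overline J$ if and only if $v(f(y))\ge v(J(y))$ for every arc $y\in X(\kk[[t]])$. Indeed, it is enough to test arcs that meet the Rees divisors of $J$ transversally at general points.

\begin{theorem}\label{thm.norm}
For every $f\in S$ we have $f^C\in\overline{\cN(f)}$. More precisely, for each $y\in X(\kk[[t]])$ there is an admissible $\pi$ with $v((N_\pi f)(y))\le C\,v(f(y))$.
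\end{theorem}

\begin{proof}
If $e=1$, then $N_\pi f=f$. So assume $e\ge2$ and $f(y)\ne0$.

Let $\cU$ be the variety of admissible maps. The universal projection $\cU\times X\to\cU\times\Aff^d$ is finite of degree $e$. It is flat away from the image of $\cU\times\operatorname{Sing}X$, and this image contains no fiber $\{\pi\}\times\Aff^d$. Hence the universal norm of $f$ specializes to $N_\pi f$ for each $\pi$. Its value along $y$ is a power series in $t$ whose coefficients are regular functions on $\cU$. So it suffices to prove the inequality for the generic point $\pi$ of $\cU$. We take $\kk'$ to be an algebraic closure of $\kk(\cU)$.

By (N2), $(N_\pi f)(y)$ is a product of $e$ values $f(y')$, where $y'\in X(K)$ and $\pi(y')=\pi(y)$. These points lie in $X(K^\circ)$ because $\pi|_X$ is finite. We show that each factor has valuation at most $e^{6d+4\mu-4}v(f(y))$. This is clear if $y'=y$.

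If $y'\ne y$, write $y'=y+t^s\omega$ with $s\ge0$ and $v(\omega)=0$. The residue $\xi$ of $\omega$ is a nonzero vector with $\pi(\xi)=0$. So the smallest $\kk$-subvariety of $\PP^{n-1}$ containing $[\xi]$ meets the generic linear space of codimension $d$. It must then have dimension at least $d$. Thus $\kk(\xi)$ has transcendence degree at least $d$ over $\kk$.

If $s>0$, we apply Proposition \ref{prop.harnack}. If $s=0$, the residue of $y'$ is a generic point of $X$ over $\kk$, and so $v(f(y'))=0$.
\end{proof}

\begin{theorem}\label{thm.main}
Let $I\subseteq S$ be a nonzero proper ideal of big height $h$.
\begin{enumerate}
\item If $f\in S$ lies in $\overline{I^{hCr}}S_Q$ for all $Q\in\Ass(S/I)$, then $f\in\overline{I^r}$.
\item We have $I^{(hCr)}\subseteq\overline{I^r}$ for all $r\ge1$, and $\rhat(I)\le hC$.
\item Every graded family $\fa_\bullet$ of nonzero ideals satisfies
$$\rhat(\fa_\bullet,\overline{I^\bullet})\le hC\max_{Q\in\Ass(S/I)}\rhat(\fa_\bullet S_Q,\overline{I^\bullet}S_Q).$$
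\end{enumerate}
\end{theorem}

\begin{proof}
(1) Given an arc $y$, choose $\pi$ as in Theorem \ref{thm.norm}. Proposition \ref{prop.normcont} gives $(N_\pi f)^h\in I^{hCr}$. Therefore
$$C\,v(f(y))\ge v((N_\pi f)(y))\ge Cr\,v(I(y)).$$
This holds for all $y$, so $f\in\overline{I^r}$.

(2) The containment is a special case of (1). It shows that $\rho(I^{(\bullet)},\overline{I^\bullet})\le hC$, and this number equals $\rhat(I)$ by \cite[Corollary 4.7]{HKNN}.

(3) In a Noetherian domain, $\rho$ and $\rhat$ agree when the second family consists of the integral closures of the powers of an ideal \cite[Lemma 4.1]{HKNN}. Let $\lambda$ denote the maximum in the statement. If $s/r>hC\lambda$, then $\fa_s\subseteq\overline{I^{hCr}}S_Q$ for all $Q\in\Ass(S/I)$. By (1), $\fa_s\subseteq\overline{I^r}$.
\end{proof}

Brian\c con--Skoda theorems remove the integral closure without changing the slope.

\begin{corollary}\label{cor.ordinary}
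There is an integer $c\ge0$, depending only on $X$, such that
$$I^{(hC(r+c))}\subseteq I^r$$
for all $r\ge1$ and all nonzero proper ideals $I\subseteq S$ of big height $h$. If $X$ has rational singularities, one can take $c=d-1$, and then $\rho(I)\le dhC$.
\end{corollary}

\begin{proof}
By \cite[Theorem 4.13]{Hu}, there is a $c$ such that $\overline{I^{r+c}}\subseteq I^r$ for all $I$ and $r$. For rational singularities, $c=d-1$ works by \cite{LT}. Now apply Theorem \ref{thm.main}(2), and note that $r+d-1\le dr$.
\end{proof}

Normality cannot simply be dropped, even in degree three.

\begin{example}
Let $S=\kk[u^2-1,\,u(u^2-1),\,z]\subseteq\kk[u,z]$, the ring of the cylinder over a nodal cubic. Let $P=(u-1-z)\kk[u,z]\cap S$, and let $w$ be the order of vanishing at $(u,z)=(-1,0)$. Elements of $P$ vanish at $(1,0)$, hence also at $(-1,0)$, so $w(P)\ge1$. For every $m$, the element $(u^2-1)(u-1-z)^m$ lies in $P^{(m)}$ and has $w$-value $1$. Thus $P^{(m)}\not\subseteq\overline{P^2}$ for all $m$, and $\rhat(P)=\infty$.
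\end{example}

\section{Primes with large asymptotic resurgence}\label{sec.lower}

The exponent $\mu$ entered the upper bound through \eqref{eq.phi}, where each sheet can multiply the order of $f$ by a power of $e$. In this section we construct surfaces on which such repeated growth takes place.

\begin{theorem}\label{thm.lower}
Let $\mu\ge2$ and $b\ge1$. In the field $\kk(x,z)$ put
$$s_i=\frac{z^{ib+1}}{x-z^{ib}}\quad(1\le i\le\mu),\qquad S=\kk[z,s_1,\dots,s_\mu],\qquad Q=(s_1,\dots,s_\mu).$$
Then $X=\Spec S\subseteq\Aff^{\mu+1}$ is a normal surface of degree at most $2b\mu^3$, and its points have multiplicity at most $\mu$. The ideal $Q$ is a prime of height one, and $\rhat(Q)>b^{\mu-1}$.
\end{theorem}

\begin{proof}
\emph{Normality and multiplicity.} Put $g=1/(x-z^b)$ and $\theta_i=z^b-z^{ib}$. We have
$$\frac1{x-z^{ib}}=\frac{g}{1+\theta_ig}\qquad\text{and}\qquad\frac1{1+\theta_ig}=1-\frac{\theta_i}{x-z^{ib}}.$$
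So $S[1/z]$ is the localization of $\kk[z,g]$ at $z$ and the elements $1+\theta_ig$. It is regular, and in it each $s_i$ is a unit times $g$. It follows that $S/Q=\kk[z]$.

The identity $(s_i+z)/s_i=x/z^{ib}$ gives
$$(s_i+z)s_j=z^{(j-i)b}(s_j+z)s_i\qquad\text{for }i<j .$$
Hence $S/zS$ is a quotient of the coordinate ring of the union of the $\mu$ coordinate axes in $\Aff^\mu$.

Let $v_i$ be the $z$-adic valuation of $\kk(s_i)(z)=\kk(x,z)$. From $x=z^{ib}(1+z/s_i)$ we find
\begin{equation}\label{eq.values}
v_i(z)=1,\qquad v_i(s_j)=\begin{cases}1&\text{if }j<i,\\0&\text{if }j=i,\\(j-i)b+1&\text{if }j>i.\end{cases}
\end{equation}
The center $P_i$ of $v_i$ on $S$ has $S/P_i=\kk[s_i]$. So every axis occurs, and $S/zS$ is the reduced ring of their union. Since $S[1/z]$ is regular and $S/zS$ is reduced, $S$ is normal by Serre's criterion. The multiplicity of $S$ at a point of $\{z=0\}$ is at most that of $S/zS$, hence at most $\mu$.

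\smallskip
\emph{Degree.} After clearing denominators, an affine hyperplane section of $X$ is given by a polynomial of degree at most $\mu$ in $x$ and at most $D=1+b\mu(\mu+1)/2$ in $z$. By B\'ezout's theorem on $\PP^1\times\PP^1$, two general such sections meet on $X$ in at most $2\mu D\le2b\mu^3$ points.

\smallskip
\emph{Resurgence.} By \eqref{eq.values},
$$\dv(z)=\sum_iP_i,\qquad\dv(s_j/z)=Q-P_j+b\sum_{i<j}(j-i)P_i .$$
Define recursively
$$g_j=\frac{s_j}{z}\prod_{i<j}g_i^{(j-i)b},\qquad n_j=1+b\sum_{i<j}(j-i)n_i .$$
Then $\dv(g_j)=n_jQ-P_j$ and $n_j\ge b^{j-1}$. The function $f=zg_1\cdots g_\mu$ has divisor $mQ$, where $m=\sum_jn_j>b^{\mu-1}$. Since $S$ is normal, $f\in Q^{(m)}$.

Finally, let $w$ be the $z$-adic valuation of $\kk(x/z^{\mu b})(z)$. Then $w(x-z^{ib})=ib$ for all $i\le\mu$, so $w(s_i)=w(z)=1$. Therefore $w(Q)=1$, all $w(g_j)$ vanish, and $w(f)=1$. It follows that $f^l\in Q^{(ml)}\setminus\overline{Q^{l+1}}$ for every $l$. Hence $\rhat(Q)=\rho(Q^{(\bullet)},\overline{Q^\bullet})\ge m$.
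\end{proof}

Let $R(d,e,\mu)$ be the supremum of $\rhat(I)$ over all nonzero proper ideals on normal affine varieties of dimension $d$, degree at most $e$, and multiplicity at most $\mu$ at every point.

\begin{corollary}\label{cor.order}
For $d\ge2$, $\mu\ge2$ and $e\ge2\mu^3$, we have
$$\Big\lfloor\frac{e}{2\mu^3}\Big\rfloor^{\mu-1}<R(d,e,\mu)\le d\,e^{6d+4\mu}.$$
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm.main}. For the lower bound, take the product of the surface in Theorem \ref{thm.lower} with $\Aff^{d-2}$.
\end{proof}

\begin{remark}
Taking $\mu=2$ in Theorem \ref{thm.lower} shows that dimension and multiplicity alone do not bound the asymptotic resurgence. Taking $b=2$ gives surfaces of degree at most $4\mu^3$ with $\rhat(Q)>2^{\mu-1}$. So no polynomial in the degree bounds it either.
\end{remark}

Two questions remain. Our argument uses characteristic zero most seriously in (B3), and the intercept in Corollary \ref{cor.ordinary} comes from a theorem that gives no explicit value.

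\begin{question}
Does Theorem \ref{thm.main} hold in positive characteristic, with a constant of the form $e^{O(d+\mu)}$ that is independent of the characteristic?
\end{question}

\begin{question}
Is the resurgence $\rho(I)$ itself at most $e^{O(d+\mu)}$ on every normal affine variety of degree $e\ge2$?
\end{question}

\end{document}
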